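\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wit}{\operatorname{wit}}
\allowdisplaybreaks

\title{Fooling Permutation Branching Programs\\ of Unbounded Width in Any Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Permutation branching programs are among the few space-bounded models that have pseudorandom generators with nearly logarithmic seed. If the $n$ input bits are read in a known order, this holds with no bound on the width, provided that a single state accepts. If the order is unknown, the generator of Lee, Pyne and Vadhan [RANDOM'22] for unbounded width saves only a constant factor over $n$ random bits. We construct explicit generators for programs that read their input in any order.
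\begin{itemize}
\item For unbounded width and one accepting state, the seed length is $O(\log n\,(\log\log n)^3)$ at constant error. At error $\ep$ it is $O(\log(n/\ep)\log^2(\ep^{-1}\log n)\log\log n)$.
\item For width $w$ and any accepting set, the seed length at constant error is $O(\log n\cdot\log w\cdot\log(w\log n))$. Earlier generators with a nearly logarithmic dependence on $n$ had a polynomial dependence on $w$.
\item For constant width, and for products over any fixed finite group, we obtain the optimal seed length $O(\log n)$ at every error $1/\mathrm{polylog}(n)$.
\end{itemize}
The first two results follow from a Fourier analysis of two sparse approximations of the program, one run from the start state and one from the accepting state.

\tableofcontents

\section{Introduction}

A read-once branching program of width $w$ keeps one of $w$ states and updates it as it reads each input bit. A generator $\mathcal G:\{0,1\}^s\to\{\pm1\}^n$ \emph{$\ep$-fools} such a program $f$ if
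\[
\big|\,\E_{y}[f(\mathcal G(y))]-\E_{x}[f(x)]\,\big|~\le~\ep
\]
for uniform $y$ and $x$. Nisan~\cite{Nis92} achieved seed length $O(\log^2 n)$ for polynomial width, and reducing this to $O(\log n)$ is the standard route to derandomizing logarithmic space.

Shorter seeds are known for \emph{permutation} programs, in which every update permutes the states~\cite{BRRY14,KNP11,De11,Ste12}. Cohen, Doron and Goldgraber~\cite{CDG26} obtain seed length $O(\log n\log(w/\ep))$. Hoza, Pyne and Vadhan~\cite{HPV21} showed that the width is irrelevant when only one state accepts: seed length $\widetilde O(\log n\log(1/\ep))$ suffices, and $\widetilde\Omega(\log n\log(1/\ep))$ is necessary. They also showed that a random function needs seed length $\Omega(n)$ for this model, so even the existence of a good generator is not automatic. All these upper bounds use the generator of~\cite{INW94}, whose recursion follows the order in which the bits are read.

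\paragraph{Programs in any order}
Reingold, Steinke and Vadhan~\cite{RSV13} used Fourier analysis to fool constant-width permutation programs in any order with seed length $O(\log^2 n)$. The polarizing random walks of Chattopadhyay, Hatami, Hosseini and Lovett~\cite{CHHL19}, with the Fourier bounds of Lee, Pyne and Vadhan~\cite{LPV22}, give $\widetilde O(w^2\log n)$ at constant error. Forbes and Kelley~\cite{FK18} fool all read-once programs in any order with seed length $O(\log^2 n\log(nw/\ep))$. For unbounded width, \cite{LPV22} give a generator with constant stretch. This leaves three questions.
\begin{enumerate}
\item Can programs of unbounded width be fooled in any order with a nearly logarithmic seed?
\item Can the seed be nearly logarithmic in $n$ and polylogarithmic in $w$ at the same time?
\item At constant width and error, is seed length $O(\log n)$ possible in any order? Lee and Viola~\cite{LV25} achieved it for products over $p$-groups and Dedekind groups, and named $S_3$ as a group on which no progress had been made.
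\end{enumerate}

\subsection{Our Results}
We answer all three questions affirmatively. The table gives the seed lengths at constant error.
\begin{center}\small
\begin{tabular}{lll}
\toprule
Any-order model & Earlier work & This paper\\
\midrule
Unbounded width, one accepting state & $\Theta(n)$ \cite{LPV22} & $O(\log n\,(\log\log n)^3)$\\[2pt]
Width $w$ & $\widetilde O(w^2\log n)$ \cite{CHHL19,LPV22} & $O(\log n\log w\log(w\log n))$\\
 & $O(\log^2 n\log(nw))$ \cite{FK18} & \\[2pt]
Constant width & $O(\log n\log\log n)$ \cite{CHHL19} & $O(\log n)$\\
\bottomrule
\end{tabular}
\end{center}

\subsubsection{Programs of large and unbounded width}

\begin{theorem}[Main theorem]\label{thm:main}
Let $n\ge4$, $0<\ep\le\frac12$, $a\ge1$ and $2\le w\le\infty$, and put $\ell=\log(a\ep^{-1}\log n)$. There is an explicit generator that $\ep$-fools, in any order, all permutation programs of length $n$ and width at most $w$ with at most $a$ accepting states. Its seed length is
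\[
O\Big(\log(n/\ep)\cdot\ell\cdot\min\{\ell\log\log n,\ \log w,\ \log n\}\Big).
\]
\end{theorem}

For $a=1$, $w=\infty$ and $\ep\ge1/\mathrm{polylog}(n)$, this is optimal up to a factor of $\mathrm{poly}(\log\log n)$. For smaller $\ep$, a further factor of about $\log(1/\ep)$ separates it from the lower bound of~\cite{HPV21}, and we do not close that gap. The third term of the minimum corresponds to an $\ell_2$ version of the Forbes--Kelley argument. The first two terms are the ones that allow seeds shorter than $\log^2 n$.

\subsubsection{Almost independence plus noise}
Theorem~\ref{thm:main} rests on a statement about noisy distributions, of the kind introduced by Haramaty, Lee and Viola~\cite{HLV18}. We identify $f$ with its multilinear extension. Then $f(0)$ is the acceptance probability on a uniform input, and $f(x/2)$ is the acceptance probability when each bit of $x$ is rerandomized with probability $\frac12$. Throughout, $L=\lfloor\log n\rfloor+3$.

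\begin{theorem}[Fooling with noise]\label{thm:noise}
Let $f$ be computed in any order by a permutation program of width at most $w\le\infty$ with one accepting state. Let $k$ be a positive multiple of $3$, and put $W=\min\{w,(4L)^{2k}\}$. If $X\in\{\pm1\}^n$ is $2k$-wise $\delta$-biased with $\delta\le(18W)^{-2k}$, then
\[
\big|\E f(X/2)-f(0)\big|~\le~17L\cdot2^{-k/3}.
\]
\end{theorem}

Thus $\mathrm{poly}(\log\log n)$ random bits, together with noise of constant rate, fool programs of every width. This does not follow from bounds on Fourier growth. For unbounded width, the $\ell_1$ norm of the second Fourier level can already be $n^{1/2-o(1)}$~\cite{LPV22}.

\subsubsection{Group products}
A \emph{product} over a finite group $G$ is a map $F(x)=g_1^{x_{\sigma(1)}}\cdots g_n^{x_{\sigma(n)}}g_0$ on $\{0,1\}^n$, where $g_i\in G$ and $\sigma$ is a permutation of $[n]$. The permutation computed by a program of width $w$ is a product over $S_w$.

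\begin{theorem}[Optimal seed for a fixed group]\label{thm:groups}
For every finite group $G$ there is $\beta>0$ such that the following holds for $n\ge4$ and $2^{-(\log n)^\beta}\le\ep\le\frac12$. There is an explicit generator with seed length
\[
O_G\Big(\log n\cdot\Big(1+\frac{\log(1/\ep)}{\log\log n}\Big)\Big)
\]
under which every product over $G$ is $\ep$-close, in total variation, to its law under uniform bits.
\end{theorem}

Seed length $\log n$ is necessary for every nontrivial $G$ and $\ep<\frac12$. Indeed, take a prime $p$ dividing $|G|$. Any set of fewer than $n$ strings is annihilated by a nonzero linear form modulo $p$, and such a form vanishes on at most half of $\{0,1\}^n$. Theorem~\ref{thm:groups} says nothing about error $1/n$.

\subsection{Proof techniques}

\paragraph{Removing the factor $n$.}
Forbes and Kelley~\cite{FK18} group the monomials of degree above $k$ by the position at which their degree first exceeds $k$. They bound each of the $n$ groups separately, which forces $k\ge\log n$. Each group is the product of a degree-$k$ forward vector and a difference of acceptance probabilities. The weight lemma of Braverman, Rao, Raz and Yehudayoff~\cite{BRRY14} bounds the sum of such differences in terms of the width alone, and we show that it holds for every fixed input once noise is added. The Rademacher--Menshov dyadic argument then bounds the largest forward vector, at a cost of $\log n$ in place of $n$.

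\paragraph{Two sketches.}
To remove the width, we keep only a few states in each layer. Truncations of this kind appear in work on hitting sets~\cite{HPV21,BHPP22}, where they leave width $\mathrm{poly}(n/\ep)$. The difficulty is that mass discarded at different times can gather at the accepting state. We use the frequent-items sketch of Misra and Gries~\cite{MG82}, which lowers all stored values whenever it discards one. The discarded mass is then spread over many states, and its total effect does not grow with $n$.

We apply the sketch twice. The backward sketch depends on the input, and its size $m$ determines the degree $k=O(\log m)$. The forward sketch does not depend on the input, so it preserves multilinearity. Its size $W$ is much larger than $m$, but it affects only the bias $\delta$.

\paragraph{Fixed groups.}
Koucký, Nimbhorkar and Pudlák~\cite{KNP11} analyze a product by cutting it into pieces according to the subgroups they generate. We use a decomposition of this type to show that, after a random restriction, the law of the product is essentially determined by very few coordinates of the restriction. Hashing and a deterministic search then give a restriction with a seed of $O(\log\log n)$ bits that leaves a $(\log n)^{-\Omega(1)}$ fraction of the bits free. We iterate it as in~\cite{AW89,GMRTV12}.

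\section{Preliminaries}

Logarithms are to base $2$. A generator is \emph{explicit} if it is computable in time polynomial in $n$ and its seed length. A vector is \emph{$m$-sparse} if it has at most $m$ nonzero entries.

\subsection{Permutation programs}
A permutation program consists of a finite state set $V$, a start state $s$, a set of accepting states, an order $\sigma$, and permutation matrices $P_i^+,P_i^-\in\R^{V\times V}$ for $i\in[n]$. Its width is $|V|$. Put
\[
A_i=\tfrac12(P_i^++P_i^-),\qquad B_i=\tfrac12(P_i^+-P_i^-),\qquad M_i(z)=A_i+zB_i .
\]
With a single accepting state $t$, the program computes
\[
f(z)~=~e_s^\top M_1(z_{\sigma(1)})\cdots M_n(z_{\sigma(n)})\,e_t .
\]
For $|z|\le1$ the matrix $M_i(z)$ is doubly stochastic. It therefore does not increase the $\ell_1$, $\ell_2$ or $\ell_\infty$ norm of a row or column vector. It maps $m$-sparse vectors to $2m$-sparse vectors. The parallelogram law gives, for every row vector $y$,
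\begin{equation}\label{eq:par}
\norm{yA_i}_2^2+\norm{yB_i}_2^2~=~\norm{y}_2^2 .
\end{equation}
Fixing an input bit makes the two matrices of one layer equal. So the class of programs in Theorem~\ref{thm:main} is closed under restrictions.

\subsection{Fourier analysis}
For a multilinear polynomial $\phi(z)=\sum_S\widehat\phi(S)z^S$ with scalar or vector coefficients, $\phi^{=j}$ and $\phi^{\le k}$ denote its parts of degree $j$ and of degree at most $k$.

\begin{fact}\label{fact:level}
If $\phi:\{\pm1\}^n\to[0,1]$ has mean $\mu$, then
$\big(\sum_{|S|\le k}\widehat\phi(S)^2\big)^{1/2}\le L^{k/2}\mu^{L/(L+1)}$.
\end{fact}
\begin{proof}
The hypercontractive inequality~\cite[Chapter 9]{OD14} states that $\sum_S(p-1)^{|S|}\widehat\phi(S)^2\le(\E|\phi|^p)^{2/p}$ for $1\le p\le2$. Take $p=1+1/L$ and use $\phi^p\le\phi$.
\end{proof}

\subsection{Almost independent distributions}
A random $X\in\{\pm1\}^n$ is \emph{$k$-wise $\delta$-biased} if $|\E X^S|\le\delta$ whenever $1\le|S|\le k$. It can be sampled explicitly from $O(\log k+\log\log n+\log(1/\delta))$ bits~\cite{NN93}, and with $\delta=0$ from $O(k\log n)$ bits. If $X$ is $2k$-wise $\delta$-biased and $\phi$ has degree at most $k$, then expanding the square gives
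\begin{equation}\label{eq:second}
\E\norm{\phi(X)}_2^2~\le~\sum_S\norm{\widehat\phi(S)}_2^2+\delta\Big(\sum_S\norm{\widehat\phi(S)}_2\Big)^2 .
\end{equation}

\section{Sparse Vectors and the Weight Lemma}

This section extends the weight lemma of~\cite{BRRY14} to biased bits and to sparse vectors that lose mass as they evolve. A \emph{damping} is a diagonal matrix with entries in $[0,1]$. We state everything for column vectors. Transposition gives the same statements for row vectors.

\begin{lemma}[Weight lemma with damping]\label{lem:weight}
Let $y_0,\dots,y_r$ be real $m$-sparse vectors with $y_j=D_jM_j(z_j)y_{j-1}$, where $|z_j|\le\frac12$ and each $D_j$ is a damping. Then
\[
\sum_{j=1}^r\norm{(I-D_j)M_j(z_j)y_{j-1}}_1~\le~\norm{y_0}_1
\qquad\text{and}\qquad
\sum_{j=1}^r\norm{B_jy_{j-1}}_1~\le~8m\norm{y_0}_1 .
\]
\end{lemma}
\begin{proof}
Let $\lambda_j$ be the $j$th term of the first sum. Then $\lambda_j=\norm{M_j(z_j)y_{j-1}}_1-\norm{y_j}_1\le\norm{y_{j-1}}_1-\norm{y_j}_1$, and the first bound follows.

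For a $2m$-sparse vector $y$, choose a set $U$ of exactly $2m$ coordinates containing its support, adding zero coordinates if necessary. Define
\[
\Psi(y)~=~\sum_{\{u,v\}\subseteq U}|y(u)-y(v)| .
\]
This depends only on the multiset of nonzero entries of $y$. On $\R^U$ it is a seminorm, and $\Psi(y)\le2m\norm y_1$.

\medskip\noindent\textbf{Averaging.}
We claim that if $b,b'\in\R^U$ are rearrangements of each other, then
\begin{equation}\label{eq:avg}
\Psi\big(\tfrac12(b+b')\big)~\le~\Psi(b)-\tfrac12\norm{b-b'}_1 .
\end{equation}
Adding a constant, assume $b,b'\ge0$. For $\theta\ge0$, the sets $S=\{b>\theta\}$ and $S'=\{b'>\theta\}$ have the same size $c=c(\theta)$. Let $d=d(\theta)=|S\setminus S'|$. Then
\[
\Psi(b)=\int_0^\infty c(2m-c)\,d\theta,\qquad
\tfrac12\norm{b-b'}_1=\int_0^\infty d(\theta)\,d\theta,\qquad
b+b'=\int_0^\infty(1_{S\cap S'}+1_{S\cup S'})\,d\theta .
\]
The sets $S\cap S'$ and $S\cup S'$ have sizes $c-d$ and $c+d$. So the mean of $\Psi(1_{S\cap S'})$ and $\Psi(1_{S\cup S'})$ is $c(2m-c)-d^2$. Since $d$ is an integer, $d^2\ge d$, and the triangle inequality gives~\eqref{eq:avg}.

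\medskip\noindent\textbf{Summing.}
Take $b=P_j^+y_{j-1}$ and $b'=P_j^-y_{j-1}$, which are supported on a common set $U$ of size $2m$. The vector $M_j(z_j)y_{j-1}$ equals $(1-|z_j|)\frac{b+b'}2$ plus $|z_j|$ times one of $b,b'$. By~\eqref{eq:avg}, its potential is at most $\Psi(y_{j-1})-\frac12\norm{B_jy_{j-1}}_1$. Damping changes it by a vector of $\ell_1$ norm $\lambda_j$ supported on $U$. Hence
\[
\Psi(y_j)~\le~\Psi(y_{j-1})-\tfrac12\norm{B_jy_{j-1}}_1+2m\lambda_j .
\]
Sum over $j$, and use $\Psi(y_r)\ge0$, $\Psi(y_0)\le2m\norm{y_0}_1$ and $\sum_j\lambda_j\le\norm{y_0}_1$.
\end{proof}

Our dampings come from the Misra--Gries sketch~\cite{MG82}, in the form used in~\cite{ACH13}.

\begin{definition}[Sketching step]\label{def:mg}
Let $y\ge0$. Its \emph{threshold} $\theta$ is its $(m+1)$st largest entry, or $0$ if $|V|\le m$. Put $\mathrm{MG}_m(y)=\max\{y-\theta,0\}$, entrywise. We write this as $Dy$, where $D$ is the damping with $D_{vv}=1-\theta/y(v)$ if $y(v)>\theta$ and $D_{vv}=0$ otherwise.
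\end{definition}

At most $m$ entries of $D$ are nonzero. The discarded vector $(I-D)y$ has entries in $[0,\theta]$ and $\ell_1$ norm at least $m\theta$. The first bound of Lemma~\ref{lem:weight} therefore gives the following.

\begin{fact}\label{fact:mg}
If $y_0$ is a standard basis vector and $y_j=\mathrm{MG}_m(M_j(z_j)y_{j-1})$ with $|z_j|\le\frac12$, then the thresholds sum to at most $1/m$.
\end{fact}

\section{Fooling Permutation Programs with Noise}

We now prove Theorem~\ref{thm:noise}, and fix $f,k,W,X,\delta$ as in its statement. The hypothesis on $X$ is invariant under permuting coordinates, so we may assume that $\sigma$ is the identity.

\subsection{The forward sketch}

\paragraph{Notation}
Sketch the uniform computation from the start state:
\[
\pi_0=e_s^\top,\qquad \pi_i=\mathrm{MG}_W(\pi_{i-1}A_i)=\pi_{i-1}A_iD_i .
\]
Let $\theta_i$ be the thresholds and $\Theta=\sum_i\theta_i$. If $W=w$, all thresholds vanish. Together with Fact~\ref{fact:mg}, this shows that
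\begin{equation}\label{eq:Theta}
\text{either }\ \Theta=0,\qquad\text{or }\ W=(4L)^{2k}\ \text{ and }\ \Theta\le1/W .
\end{equation}
Now use the same dampings on every input. Define multilinear row vectors by $u_0(z)=e_s^\top$ and
\[
u_i(z)=u_{i-1}(z)M_i(z_i)D_i,\qquad d_i(z)=u_{i-1}(z)M_i(z_i)(I-D_i).
\]
These are the mass kept and the mass discarded at layer $i$, and $u_i(0)=\pi_i$. For a set $S$ with largest element $i$, put $c_S=\widehat u_{i-1}(S\setminus\{i\})B_i$. Put $c_\emptyset=e_s^\top$, $\max\emptyset=0$ and $D_0=I$. Then
\begin{equation}\label{eq:evolve}
\widehat u_{\max S}(S)=c_SD_{\max S},\qquad
\widehat u_i(S)=\widehat u_{i-1}(S)A_iD_i\quad(i>\max S),
\end{equation}
and $\widehat u_i(S)=0$ for $i<\max S$. Every $\widehat u_i(S)$ is $W$-sparse, and its $\ell_1$ and $\ell_2$ norms are at most those of $c_S$.

The first estimate below iterates the weight lemma, as in~\cite{RSV13}.

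\begin{lemma}[Fourier coefficients]\label{lem:coef}
For every $j\ge0$ and every set $S_0$,
\[
\sum_{|S|=j}\norm{c_S}_1\le(8W)^j,\qquad
\sum_{|S|=j}\norm{c_S}_2^2\le1,\qquad
\sum_{i=1}^n\norm{\widehat d_i(S_0)}_1\le\norm{c_{S_0}}_1 .
\]
In particular, $N:=\sum_{|S|\le k}\norm{c_S}_1$ satisfies $N\le(9W)^k$ and $\sqrt\delta\,N\le2^{-k}$.
\end{lemma}
\begin{proof}
Fix $S$. For $i>\max S$ we have $c_{S\cup\{i\}}=\widehat u_{i-1}(S)B_i$. Lemma~\ref{lem:weight}, applied to the sequence~\eqref{eq:evolve}, gives
\[
\sum_{i>\max S}\norm{c_{S\cup\{i\}}}_1~\le~8W\norm{c_S}_1 .
\]
By~\eqref{eq:par}, $\norm{c_{S\cup\{i\}}}_2^2\le\norm{\widehat u_{i-1}(S)}_2^2-\norm{\widehat u_i(S)}_2^2$, and these terms sum to at most $\norm{c_S}_2^2$. The first two bounds follow by induction on $j$.

For the third, let $i_0=\max S_0$. Layers before $i_0$ contribute nothing. If $i_0\ge1$, layer $i_0$ contributes $\norm{c_{S_0}(I-D_{i_0})}_1$. The later layers contribute at most $\norm{c_{S_0}D_{i_0}}_1$, by Lemma~\ref{lem:weight}. These two quantities sum to $\norm{c_{S_0}}_1$.
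\end{proof}

\begin{lemma}[Maximal inequality]\label{lem:max}
For $0\le j\le k$, we have $\E\max_{i}\norm{u_i^{=j}(X)}_2\le2L$.
\end{lemma}
\begin{proof}
For $j=0$ the maximum is at most $1$, so let $j\ge1$. For a dyadic interval $I\subseteq[n]$ with right endpoint $r$, put
\[
h_I~=~\sum_{|S|=j,\ \max S\in I}\widehat u_r(S)X^S .
\]
Each prefix $[i]$ is a disjoint union of at most $L$ dyadic intervals. By~\eqref{eq:evolve}, $u_i^{=j}(X)$ is the sum of $h_IA_{r+1}D_{r+1}\cdots A_iD_i$ over these intervals. The matrices are contractions, so Cauchy--Schwarz gives
\[
\max_i\norm{u_i^{=j}(X)}_2^2~\le~L\sum_{I\text{ dyadic}}\norm{h_I}_2^2 .
\]
Dyadic intervals of the same length are disjoint. By~\eqref{eq:second} and Lemma~\ref{lem:coef}, those of any one length contribute at most $1+\delta N^2\le2$ in expectation. There are at most $L$ lengths, so the expected square of the maximum is at most $2L^2$.
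\end{proof}

\begin{lemma}[Discarded mass]\label{lem:lost}
$\E\sum_{i=1}^n\norm{d_i^{\le k}(X/2)}_2\le4\cdot2^{-k}$.
\end{lemma}
\begin{proof}
Halving the input only shrinks the coefficients. So by~\eqref{eq:second} and Lemma~\ref{lem:coef}, the left side is at most
\[
\sum_i\Big(\sum_{|S|\le k}\norm{\widehat d_i(S)}_2^2\Big)^{1/2}+\sqrt\delta\,N ,
\]
and $\sqrt\delta N\le2^{-k}$. The vector $u_{i-1}(z)$ is supported on a set of at most $W$ states that does not depend on $z$. Hence at most $2W$ coordinates of $d_i$ are nonzero polynomials. On $\{\pm1\}^n$ each of them takes values in $[0,1]$. Its mean is an entry of $d_i(0)=\pi_{i-1}A_i(I-D_i)$, and so is at most $\theta_i$. By Fact~\ref{fact:level} and H\"older's inequality, the sum over $i$ is at most
\[
\sqrt{2W}\,L^{k/2}\sum_i\theta_i^{L/(L+1)}
~\le~\sqrt{2W}\,L^{k/2}\,n^{1/(L+1)}\,\Theta^{L/(L+1)}
~\le~3\sqrt W\,L^{k/2}\,\Theta^{3/4}.
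\]
Here we used $n^{1/(L+1)}\le2$, $L\ge3$ and $\Theta\le1$. By~\eqref{eq:Theta}, the last expression is either zero or at most $3L^{k/2}W^{-1/4}=3\cdot2^{-k}$.
\end{proof}

\subsection{The backward sketch}

The next lemma compares $f$ with the low-degree part of the forward sketch. It holds for each input separately, which is why the sketch in its proof may depend on the input.

\begin{lemma}[Pointwise approximation]\label{lem:point}
For every integer $m\ge1$ and every $z\in[-\frac12,\frac12]^n$,
\[
\big|f(z)-u_n^{\le k}(z)e_t\big|~\le~\frac1m+\sum_i\norm{d_i^{\le k}(z)}_2
+4m\max_i\norm{u_i^{=k}(z)}_2+\sqrt{\frac2m}\,\max_i\norm{u_i^{\le k}(z)}_2 .
\]
\end{lemma}
\begin{proof}
Write $M_i=M_i(z_i)$, and evaluate all polynomials at $z$. Define column vectors
\[
q_n=e_t,\qquad q_{i-1}=\mathrm{MG}_m(M_iq_i)=M_iq_i-r_i .
\]
We have $\norm{q_i}_1\le1$, and each $r_i$ is $2m$-sparse. Fact~\ref{fact:mg} and Lemma~\ref{lem:weight}, with the layers taken in reverse, give
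\begin{equation}\label{eq:back}
\sum_i\norm{r_i}_\infty\le\frac1m,\qquad
\sum_i\norm{r_i}_2\le\sqrt{\frac2m},\qquad
\sum_i\norm{B_iq_i}_1\le8m .
\end{equation}
Since $M_1\cdots M_ne_t=q_0+\sum_iM_1\cdots M_{i-1}r_i$, the first bound shows that $|f(z)-e_s^\top q_0|\le1/m$.

Next take the part of degree at most $k$ in the polynomial identity $u_{i-1}M_i=u_i+d_i$. As $u_{i-1}$ does not involve $z_i$, we obtain
\[
u_{i-1}^{\le k}M_i~=~u_i^{\le k}+d_i^{\le k}+z_i\,u_{i-1}^{=k}B_i .
\]
Multiply on the right by $q_i$ and substitute $M_iq_i=q_{i-1}+r_i$:
\[
u_{i-1}^{\le k}q_{i-1}-u_i^{\le k}q_i~=~d_i^{\le k}q_i+z_i\,u_{i-1}^{=k}B_iq_i-u_{i-1}^{\le k}r_i .
\]
Summed over $i$, the left side is $e_s^\top q_0-u_n^{\le k}e_t$. In absolute value, the three terms on the right are at most $\norm{d_i^{\le k}}_2$, $\frac12\norm{u_{i-1}^{=k}}_2\norm{B_iq_i}_1$ and $\norm{u_{i-1}^{\le k}}_2\norm{r_i}_2$. The lemma follows from~\eqref{eq:back}.
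\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
Since $u_i^{=j}(X/2)=2^{-j}u_i^{=j}(X)$, Lemma~\ref{lem:max} gives
\[
\E\max_i\norm{u_i^{=k}(X/2)}_2\le2L\cdot2^{-k},\qquad
\E\max_i\norm{u_i^{\le k}(X/2)}_2\le4L .
\]
Apply Lemma~\ref{lem:point} with $m=2^{2k/3}$, and use Lemma~\ref{lem:lost}:
\[
\E\big|f(X/2)-u_n^{\le k}(X/2)e_t\big|
~\le~\frac1m+4\cdot2^{-k}+8mL\,2^{-k}+\frac{6L}{\sqrt m}
~\le~(14L+5)\,2^{-k/3}.
\]
The polynomial $u_n^{\le k}e_t$ has constant term $\pi_ne_t$, and its coefficients have total absolute value at most $N$. Hence
\[
\big|\E\,u_n^{\le k}(X/2)e_t-\pi_ne_t\big|~\le~\delta N~\le~2^{-k}.
\]
Finally, $f(0)-\pi_ne_t=\sum_id_i(0)A_{i+1}\cdots A_ne_t$. The $i$th term lies in $[0,\theta_i]$, and $\Theta\le2^{-k}$ by~\eqref{eq:Theta}. The three errors add up to at most $(14L+7)2^{-k/3}\le17L\cdot2^{-k/3}$.
\end{proof}

\section{From Noise to a Generator}

We remove the noise with the polarizing random walk of~\cite{CHHL19}. The argument in this section is theirs, and we include it to track the parameters.

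\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be as in Theorem~\ref{thm:noise}. Multiplying it by a global random sign makes each coordinate uniform and increases no bias. Let $X_1,\dots,X_T$ be independent copies. With all operations taken coordinatewise, put
\[
Z_0=0,\qquad Z_j=Z_{j-1}+\tfrac12(1-|Z_{j-1}|)\,X_j~\in~[-1,1]^n .
\]
The generator outputs $\sgn(Z_T)$, where $\sgn(0)=1$.

Let $F$ be a program with at most $a$ accepting states. For fixed $z$, the function $y\mapsto F(z+(1-|z|)y)$ is an average of restrictions of $F$: fix each coordinate $i$ to $\sgn(z_i)$ independently with probability $|z_i|$. Each restriction is a sum of at most $a$ programs with one accepting state. Theorem~\ref{thm:noise} therefore gives
\[
|\E F(Z_j)-\E F(Z_{j-1})|~\le~17aL\cdot2^{-k/3}.
\]

Fix a coordinate $i$ and put $\xi_j=1-|Z_j(i)|$. Then $\xi_j\le\xi_{j-1}\big(1-\frac12\sgn(Z_{j-1}(i))X_j(i)\big)$. Since $\frac12(\sqrt{1/2}+\sqrt{3/2})<0.97$, we get $\E\xi_T\le\E\sqrt{\xi_T}\le0.97^T$. The partial derivatives of $F$ are at most $1$ in absolute value on $[-1,1]^n$. So the total error, including the rounding, is at most
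\[
17aLT\cdot2^{-k/3}+n\cdot0.97^T .
\]
This is at most $\ep$ for some $T=O(\log(n/\ep))$ and $k=O(\ell)$. One copy of $X$ can be sampled from
\[
O(k\log W+\log\log n)~=~O\big(\ell\cdot\min\{\ell\log\log n,\ \log w\}\big)
\]
bits. Alternatively, it can be sampled with $\delta=0$ from $O(\ell\log n)$ bits. Multiplying by $T$ gives the theorem.
\end{proof}

\section{Products over a Fixed Group}

This section proves Theorem~\ref{thm:groups}. Fix a nontrivial finite group $G$, and let $h$ be the largest number of strict inclusions in a chain of its subgroups. A restriction of a product is again a product, because constants can be moved to the right by conjugation. We index the bits of a product in the order in which it reads them.

\subsection{Saturated intervals}

\paragraph{Notation}
For an interval $I\subseteq[n]$, let $H_I=\langle g_i:i\in I\rangle$. Its \emph{witness} $\wit(I)$ is the set of $i\in I$ with $g_i\notin\langle g_j:j\in I,\ j<i\rangle$. It has at most $h$ elements. Call $I$ \emph{$T$-saturated} if $H_I$ is trivial, or if $I$ contains $T$ disjoint intervals $I'$ with $H_{I'}=H_I$.

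\begin{lemma}\label{lem:partition}
For every $T\ge1$, the set $[n]$ can be partitioned into at most $(2T)^h$ intervals, each of which is a singleton or $T$-saturated.
\end{lemma}
\begin{proof}
Suppose that $I$ is neither. Starting from the left, repeatedly cut off a shortest prefix that generates $H_I$. This succeeds fewer than $T$ times, and what remains generates a proper subgroup of $H_I$. Each prefix, without its last position, also generates a proper subgroup. So $I$ splits into at most $2T$ intervals, each a singleton or generating a proper subgroup. Recursing on these terminates within depth $h$.
\end{proof}

\begin{lemma}\label{lem:mix}
There is $\lambda=\lambda(G)<1$ with the following property. Let $I$ contain disjoint intervals $I_1,\dots,I_m$ that each generate $H_I$. Let the bits in their witnesses be uniform and independent, and fix the other bits arbitrarily. Then $\prod_{i\in I}g_i^{x_i}$ is within total variation distance $\sqrt{|G|}\,\lambda^m$ of the uniform distribution on $H_I$.
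\end{lemma}
\begin{proof}
Consider one interval $I'$ among the $m$, with witness $i_1<\dots<i_d$. Let $H_j=\langle g_{i_1},\dots,g_{i_j}\rangle$. Let $y$ be the product over $I'$ when all witness bits are $0$, and let $y_j$ be the product when only the witness bit $i_j$ is $1$. All factors before position $i_j$ lie in $H_{j-1}$, so $y_jy^{-1}$ is a conjugate of $g_{i_j}$ by an element of $H_{j-1}$. By induction on $j$, the elements $y_1y^{-1},\dots,y_jy^{-1}$ generate $H_j$. For $j=d$ they generate $H_I$.

Let $\nu$ be the law of the product over $I'$. The operator $\phi\mapsto\phi*\nu$ on $\ell_2(H_I)$ is an average of right translations. By strict convexity, it preserves the norm of $\phi$ only if all these translates of $\phi$ coincide. In that case $\phi$ is invariant under right translation by each $y_jy^{-1}$, so it is constant. The operator therefore has norm less than $1$ on functions of mean zero. The values of $\nu$ are multiples of $2^{-h}$, so there are finitely many pairs $(H_I,\nu)$. Let $\lambda$ be the largest of their norms.

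The fixed factors outside $I_1,\dots,I_m$ lie in $H_I$ and act as isometries. Thus the law of the whole product is within $\lambda^m$ of uniform in $\ell_2$, and Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{One restriction}

Let $K$ be a large integer, and put
\[
T=K^{h+1},\qquad J=(2T)^h,\qquad J'=hTJ,\qquad
\zeta=J\big(e^{-K/8}+\sqrt{|G|}\,\lambda^{K/2}\big)=2^{-\Omega_G(K)} .
\]
Let $\Sigma=\{0,1\}\times[K]$. A string $\rho\in\Sigma^n$ defines a restriction: if $\rho_i=(b,c)$, then bit $i$ is \emph{free} when $c=1$ and is fixed to $b$ otherwise. Let $F_\rho$ be the law of $F$ when the free bits are uniform. For uniform $\rho$, the average of $F_\rho$ is the law of $F$ under uniform bits.

A \emph{test} is a function $\Sigma^j\to[0,1]$ with $j\le J'$. A random string \emph{$\eta$-fools} a test if, on every $j$-tuple of distinct coordinates, the expectation of the test is within $\eta$ of its expectation under the uniform distribution. This notion does not depend on the order of the coordinates.

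\begin{claim}\label{claim:tests}
There is a family $\mathcal T$ of $2^{O_G(J')}$ tests, depending only on $G$ and $K$, with the following property. If $\rho$ $\eta$-fools $\mathcal T$, then each bit is free with probability at most $1/K+\eta$. Moreover, for every product $F$, the average of $F_\rho$ is within total variation distance $2\zeta+(|G|+1)\eta$ of the law of $F$ under uniform bits.
\end{claim}
\begin{proof}
Take the partition from Lemma~\ref{lem:partition}. In each saturated interval with $H_I$ nontrivial, choose $T$ disjoint subintervals that generate $H_I$. Call $\rho$ \emph{bad} if, in some such interval, fewer than $K/2$ of the $T$ witnesses are entirely free. For uniform $\rho$, the witnesses are free independently, each with probability at least $K^{-h}$. By the Chernoff bound, $\rho$ is then bad with probability at most $Je^{-K/8}$.

Let $F^*_\rho$ be the law obtained from $F_\rho$ by replacing the product over each saturated interval $I$ with an independent uniform element of $H_I$. If $\rho$ is not bad, condition on the free bits outside the entirely free witnesses and apply Lemma~\ref{lem:mix}. This shows that $F_\rho$ and $F_\rho^*$ are within distance $J\sqrt{|G|}\lambda^{K/2}$.

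The indicator of badness reads at most $J'$ coordinates. As a test, it is specified by the sizes of at most $TJ$ witnesses. For $g\in G$, the function $\rho\mapsto F_\rho^*(g)$ reads only the singletons. It is specified by $g$, $g_0$ and a list of at most $J$ elements and subgroups. Let $\mathcal T$ consist of all tests of these two forms, together with the test that one bit is free.

The averages of $F_\rho$ and $F^*_\rho$ are within $\zeta$ of each other for uniform $\rho$, and within $\zeta+\eta$ for the given $\rho$. The two averages of $F_\rho^*$ are within $|G|\eta$ of each other. Adding these bounds proves the claim.
\end{proof}

\begin{claim}\label{claim:sample}
A string $\rho\in\Sigma^n$ that $\eta$-fools $\mathcal T$ can be sampled from $O_G(\log(J'L/\eta))$ bits in time $\mathrm{poly}(n)\cdot(J'L/\eta)^{O_G(J')}$.
\end{claim}
\begin{proof}
Let $Q$ be the least power of two that is at least $2J'^2L/\eta$. View the binary digits of $i\in[n]$ as the coefficients of a polynomial of degree less than $L$. Let $\varphi(i)$ be its value at a random point of $\mathbb F_Q$, the same point for all $i$. On any $J'$ coordinates, $\varphi$ is injective except with probability $\eta/2$.

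Placing the tests of $\mathcal T$ on tuples of distinct coordinates of $\Sigma^Q$ gives $N'\le Q^{J'}|\mathcal T|$ functions. By Hoeffding's inequality, some list of $O(\eta^{-2}\log N')$ strings in $\Sigma^Q$ estimates all their means within $\eta/2$. We take the length of the list to be a power of two. Such a list can be found by the method of conditional expectations, applied one symbol at a time to the sum of the exponential moments in Hoeffding's proof. Each moment factors over the strings, and each factor is computed by enumerating at most $(2K)^{J'}$ assignments.

Choose a uniform string $R$ from the list and set $\rho_i=R_{\varphi(i)}$. The two sources of error add up to $\eta$.
\end{proof}

\subsection{Iterating the restriction}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
We may assume that $n$ is large in terms of $G$, since otherwise the generator can output uniform bits. Set
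\[
\alpha=\frac1{4(h+1)^2},\qquad \beta=\frac\alpha2,\qquad
K=\lceil(\log n)^\alpha\rceil,\qquad \eta=\frac{\ep}{10|G|\log n}.
\]
Then $J'=O_G((\log n)^{1/4})$ and $\zeta\le\eta\le1/K$. Also $J'\log(J'L/\eta)=o(\log n)$. So the sampler of Claim~\ref{claim:sample} runs in polynomial time, and it uses $O_G(\log\log n+\log(1/\ep))$ bits.

Draw $r=\lceil\log(2n/\ep)/\log(K/2)\rceil=O_G(\log n/\log\log n)$ independent restrictions from this sampler. Give each bit its value from the first restriction that fixes it, and the value $0$ if none does. The seed length is as stated.

Products are closed under restrictions, so Claim~\ref{claim:tests} applies in every round. With the remaining free bits taken uniform, each round changes the law of $F$ by at most $(|G|+3)\eta$. Some bit stays free through all $r$ rounds with probability at most $n(2/K)^r\le\ep/2$. Since $r\le\log n$, the total error is at most $r(|G|+3)\eta+\ep/2\le\ep$.
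\end{proof}

\end{document}
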